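\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\rv}{{\rm v}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Critical curvature bounds of every order]{Critical Curvature Bounds of Every Order on Noncollapsed Einstein Manifolds}
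\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a noncollapsed Einstein manifold of any dimension, $\nabla^j\Rm$ obeys an a priori $L^{4/(j+2)}$ bound for every $j\ge0$. All these exponents are optimal. The cases $j=0$ and $j=1$ are theorems of Jiang and Naber \cite{JN}, and $j=2$ is an $L^1$ Hessian estimate for the curvature. We also bound $\nabla^{j+1}f$ in $L^{4/j}$ for bounded harmonic functions $f$, which for $j=1$ is the endpoint of an estimate of Cheeger and Naber \cite{CN}.

More generally, we show that the scale invariant curvature is summable over all scales to every positive power. Since the powers are arbitrarily small, one has to prevent the bubbles in a neck region from being sparse. We do this with a conservation law for the Bochner energies of approximate cylindrical coordinates. It shows that these energies cannot concentrate purely on a null subset of the singular axis, and it leads to a discrete superconvexity estimate.
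\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Einstein equation and a lower volume bound do not bound the curvature pointwise, because Ricci-flat ALE spaces can bubble off along a set of codimension four. They do bound it in an integral sense. Cheeger and Naber \cite{CN} proved the codimension four conjecture, together with $L^q$ curvature bounds for $q<2$. Their estimate for the regularity scale also bounds $\nabla^j\Rm$ in $L^q$ for all $q<4/(j+2)$. Jiang and Naber \cite{JN} reached the critical exponent in the first two cases. They proved the $L^2$ conjecture for $\Rm$, and an $L^{4/3}$ bound for $\nabla\Rm$.

Critical bounds on second derivatives are known for related equations. Naber and Valtorta \cite{NV} bounded $\nabla^2F_A$ in $L^1$ for stationary Yang--Mills connections, and Li \cite{Li} recently bounded the Hessian of a stationary harmonic map in $L^1$. For Einstein metrics we know of no critical bound in the literature beyond $j=1$. One is led to ask: \textit{Does every derivative of the curvature of a noncollapsed Einstein manifold satisfy an a priori bound at its critical exponent?}

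We show that it does. Throughout the paper $(M^n,g,p)$ is a complete pointed Riemannian manifold with $n\ge4$, and we assume:
\begin{enumerate}
\item[(A1)] \textbf{Einstein condition:} $\Ric=\lambda g$ with $|\lambda|\le n-1$.
\item[(A2)] \textbf{Noncollapsing:} $\Vol(B_1(p))\ge\rv>0$.
\end{enumerate}

\begin{theorem}\label{t:main}
Let $(M^n,g,p)$ satisfy $(A1)$ and $(A2)$. For every integer $j\ge0$ there is $C(n,\rv,j)<\infty$ such that the following hold.
\begin{enumerate}
\item[$(a)$] \textbf{Critical curvature bound:}
\[\int_{B_1(p)}|\nabla^j\Rm|^{\frac4{j+2}}\le C(n,\rv,j).\]
\item[$(b)$] \textbf{Critical bound for harmonic functions:} if $j\ge1$ and $f$ is harmonic on $B_2(p)$ with $|f|\le1$, then
\[\int_{B_1(p)}|\nabla^{j+1}f|^{\frac4j}\le C(n,\rv,j).\]
\end{enumerate}
\end{theorem}

In particular $\int_{B_1(p)}|\nabla^2\Rm|\le C$ and $\int_{B_1(p)}|\nabla^2f|^4\le C$. The second bound was obtained in \cite{CN} for exponents less than four. By scaling, a complete Ricci-flat manifold with Euclidean volume growth satisfies $\int_{B_R}|\nabla^j\Rm|^{4/(j+2)}\le CR^{n-4}$ for all $R>0$.

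Part (a) is the case $q=4/(j+2)$ of a more general estimate. For nonflat $M$ define the regularity scale
\[\rho(x)=\sup\{r>0:\ |\Rm|\le r^{-2}\text{ on }B_r(x)\}.\]

\begin{theorem}\label{t:allq}
Let $(M^n,g,p)$ be nonflat and satisfy $(A1)$ and $(A2)$. For every integer $j\ge0$ and every $q>0$,
\[\int_{B_1(p)}\big(\rho^{j+2}|\nabla^j\Rm|\big)^q\,\rho^{-4}\le C(n,\rv,j,q).\]
\end{theorem}

Both curvature statements are sharp. On the product of $\dR^{n-4}$ with an Eguchi--Hanson space of size $t\to0$ we have $\int_{B_1}|\nabla^j\Rm|^q\ge ct^{4-q(j+2)}$ and $\int_{B_1}\rho^{-4}\ge c\log(1/t)$. Thus the exponent in Theorem \ref{t:main}(a) cannot be raised, and Theorem \ref{t:allq} fails for $q=0$.

Let us explain the difficulty. Volume monotonicity makes the scale invariant curvature \emph{square} summable on a neck region \cite{JN}. Scalar superconvexity arguments as in \cite{JN,NV}, combined with the improved Kato inequality of \cite{BKN}, are suited to powers down to about $(n-3)/(n-1)$. They can therefore be expected to handle small $j$, including $j=2$. For smaller powers there is a new obstacle. The far field of one isolated small bubble, raised to a small power, can outweigh the $(n-4)$-content of that bubble. So we have to show that bubbles do not occur in isolation. We make no assumption on their type.

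Our tool is a map $(u,w)$ with $\Delta u=0$ and $\Delta w=8$, which approximates $(y,|z|^2)$ on $\dR^{n-4}\times\dR^4/\Gamma$. Here $u$ is a Cheeger--Colding splitting map. The function $w$ and its Bochner formula were used on ALE spaces by Biquard and Hein \cite{BH}. We find a combination of the Bochner formulas for $(u,w)$ in which all linear terms cancel. In a blow-up limit it becomes a divergence constraint on the concentrated Hessian energy. The theorem of De Philippis and Rindler \cite{DPR}, which builds on Allard's strong constancy lemma \cite{All}, then shows that this energy is not purely singular. The outcome is a three-scale inequality in the spirit of Simon \cite{Sim}.

\subsubsection*{Outline of this paper}
Section 2 collects standard material. Section 3 states the neck structure and neck decomposition theorems of \cite{JN}. In Section 4 we introduce cylindrical maps and their excess, and prove the conservation law. Section 5 studies the defect measures of a blow-up sequence. In Section 6 we prove the superconvexity estimate and deduce a Dini estimate with arbitrary exponent. Section 7 proves Theorem \ref{t:allq}. Harmonic functions are treated in the appendix.

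\subsubsection*{Declaration on the Use of AI}
This paper was produced by an AI system.

\section{Preliminaries}

We put $k=n-4$. Greek indices $\alpha,\beta$ run from $1$ to $k$ and are summed when repeated. When $k=0$ the objects carrying such indices are absent, and Lebesgue measure on $\dR^0$ is the unit point mass.

\subsection{Basic computations on Einstein manifolds}
For a symmetric $2$-tensor $T$ let $\cP T=\Delta T+2\mathring R(T)-2\lambda T$ be the Lichnerowicz Laplacian, where the curvature action $\mathring R$ is normalized by $\mathring R(g)=\Ric$. Then $\cP g=0$. If $\Delta f$ is constant, then (see \cite{Bes})
\begin{equation}\label{e:commute}
\Delta\,df=\lambda\,df,\qquad \cP\nabla^2f=0,\qquad \Rm(\cdot,\cdot)\nabla f=\pm\, d^\nabla\nabla^2f,
\end{equation}
where $d^\nabla$ is the antisymmetrized covariant derivative. Also $\Delta\Rm=\Rm*\Rm$. By interior estimates, if $|\Rm|\le r^{-2}$ on $B_r(x)$ then
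\begin{equation}\label{e:shi}
r^j|\nabla^j\Rm|(x)\le C(n,j)\sup_{B_{r/2}(x)}|\Rm|.
\end{equation}
In particular $\rho^{j+2}|\nabla^j\Rm|\le C(n,j)$.

\begin{lemma}\label{l:algebra}
Let $R$ be an algebraic curvature tensor on $\dR^n$ with $\Ric=\lambda g$, and let $v_1,\dots,v_{n-3}$ be orthonormal. Then $|R|\le C(n)\sum_m|R(\cdot,\cdot)v_m|$.
\end{lemma}

\begin{proof}
The right side is a seminorm on the linear space of such tensors. If it vanishes, then $\Ric(v_1,\cdot)=0$, so $\lambda=0$. Moreover $R$ is then a curvature tensor on the three-dimensional orthogonal complement of the $v_m$, where it is determined by its Ricci tensor. Hence $R=0$, and the seminorm is a norm.
\end{proof}

\subsection{Einstein manifolds converging to a flat cone}
Let $\Gamma\subset O(4)$ be a nontrivial finite group acting freely on $S^3$. Write
\[X_\Gamma=\dR^k\times(\dR^4/\Gamma),\]
with coordinates $(y,z)$, axis $L=\{z=0\}$ and vertex $o=(0,0)$. We identify tensors on $X_\Gamma\setminus L$ with their $\Gamma$-invariant lifts to $\dR^n$. Note that \emph{a $\Gamma$-invariant affine function depends only on $y$}.

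A \emph{model sequence} is a sequence of complete Einstein manifolds $(M_i^n,g_i,x_i)$ with bounded Einstein constants $\lambda_i$ which converges to $(X_\Gamma,o)$ in the pointed Gromov--Hausdorff sense. We use the following facts, and we pass to subsequences freely.
\begin{enumerate}
\item[(F1)] The volume measures converge, and the convergence is smooth on compact subsets of $X_\Gamma\setminus L$ \cite{And,Col,CC}. In particular $\lambda_i\to0$. A lower volume bound for the unit balls bounds $|\Gamma|$.
\item[(F2)] On balls of bounded radius the Sobolev, Poincar\'e and mean value inequalities hold with uniform constants \cite{SC}.
\item[(F3)] If $\Delta f_i$ is a fixed constant and the $f_i$ are locally uniformly bounded, then $\nabla f_i$ is locally uniformly bounded \cite{CY}, and $\nabla^2f_i$ is bounded in $L^3_{loc}$ \cite[Theorem 7.20]{CN}. A subsequence converges locally uniformly, and smoothly away from $L$.
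\end{enumerate}

We say that tensors $T_i$ \emph{do not concentrate} if, on each compact subset of their domain, the upper limit of $\int|T_i|^2$ over the points within distance $t$ of the axis tends to zero as $t\to0$. By (F1) this holds if $T_i$ is bounded in $L^q_{loc}$ for some $q>2$, or if $T_i\to0$ in $L^2_{loc}$.

Let $\chi_t(z)$ be a radial cutoff function which vanishes for $|z|\le t$, equals one for $|z|\ge2t$, and satisfies $t|\nabla\chi_t|+t^2|\nabla^2\chi_t|\le C$.

\begin{lemma}\label{l:remove}
Let $T\in L^2$ on a Euclidean ball. If $\Delta T=S$ away from $L$, where $S$ is smooth on the whole ball, then $T$ is smooth on the whole ball.
\end{lemma}

\begin{proof}
The functions $|\nabla\chi_t|$ and $|\nabla^2\chi_t|$ are bounded in $L^2_{loc}$, and their supports shrink to $L$. Testing against $\chi_t\varphi$ and letting $t\to0$ gives $\Delta T=S$ on the ball in the sense of distributions.
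\end{proof}

\begin{lemma}\label{l:approx}
Let $f$ be a $\Gamma$-invariant polynomial with $\Delta f=c$ constant, and let $R>0$. Along a model sequence there are functions $f_i$ on $B_R(x_i)$ with $\Delta f_i=c$ which converge to $f$ locally uniformly.
\end{lemma}

\begin{proof}
Transplant $\chi_tf$ to $B_R(x_i)$ by the smooth convergence, extend it by zero near the axis, and call the result $\tilde f_i$. Then
\[\limsup_i\|\Delta\tilde f_i-c\|_{L^{2n/(n+2)}}\le Ct^{-2}\,t^{2(n+2)/n}=Ct^{4/n}.\]
Let $t=t_i\to0$ slowly, and solve $\Delta v_i=c-\Delta\tilde f_i$ with $v_i\in W_0^{1,2}(B_R(x_i))$. The Sobolev inequality gives $v_i\to0$ in $L^2$. Now $f_i=\tilde f_i+v_i$ converges to $f$ in $L^2$, and hence locally uniformly by (F2) and (F3).
\end{proof}

\subsection{Matrix valued measures}

\begin{theorem}[De Philippis--Rindler \cite{DPR}]\label{t:DPR}
Let $S$ be a $k\times k$ matrix valued Radon measure on an open subset of $\dR^k$ whose divergence is a Radon measure. Then $dS/d|S|$ has rank at most $k-1$ almost everywhere with respect to the singular part of $|S|$.
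\end{theorem}

\section{Neck regions}

This section is quoted from \cite{JN}, in the case of smooth manifolds. We fix once and for all a sufficiently small constant $\tau=\tau(n)\le10^{-3}$.

\begin{definition}[$\delta$-neck region]\label{d:neck}
Let $\cC\subset B_2(p)$ be a closed set containing $p$, with radii $0<r_x\le\delta$ for $x\in\cC$. The set $\cN=B_2(p)\setminus\bigcup_{x\in\cC}\overline B_{r_x}(x)$ is a \emph{$\delta$-neck region} if the following hold.
\begin{enumerate}
\item[$(n1)$] The balls $B_{\tau^2r_x}(x)$ are disjoint.
\item[$(n2)$] For $x\in\cC$ and $r_x\le s\le1$ there is a pointed $\delta s$-Gromov--Hausdorff map $\iota_{x,s}$ from a ball $B_{s/\delta}(o)\subset X_\Gamma$ to $B_{s/\delta}(x)$.
\item[$(n3)$] If also $B_{2s}(x)\subset B_2(p)$, then $L_{x,s}:=\iota_{x,s}(L\cap B_s(o))$ satisfies $L_{x,s}\subset B_{\tau s}(\cC)$ and $\cC\cap B_s(x)\subset B_{\delta s}(L_{x,s})$.
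\item[$(n4)$] $|r_x-r_{x'}|\le\delta\,d(x,x')$ for $x,x'\in\cC$.
\end{enumerate}
Its \emph{packing measure} is $\mu=\sum_{x\in\cC}r_x^k\delta_x$. Neck regions in other balls are defined by rescaling.
\end{definition}

Since $M$ is smooth, $(n2)$ forces $\inf_{\cC}r_x>0$ when $\delta\le\delta(n)$. Below, $r_h$ denotes the harmonic radius. On an Einstein manifold $\rho\ge c(n)r_h$.

\begin{theorem}[Neck structure \cite{JN}]\label{t:structure}
Assume $(A1)$ and $(A2)$. There is $\Lambda=\Lambda(n,\rv)$ such that every $\delta$-neck region with $\delta\le\delta(n,\rv)$ satisfies:
\begin{enumerate}
\item[$(1)$] $\Lambda^{-1}s^k\le\mu(B_s(x))\le\Lambda s^k$ whenever $x\in\cC$, $s>r_x$ and $B_{2s}(x)\subset B_2(p)$;
\item[$(2)$] $r_h\ge\Lambda^{-1}d(\cdot,\cC)$ on $\cN\cap B_1(p)$.
\end{enumerate}
\end{theorem}

A covering argument gives $\mu(B_{7/4}(p))\le C(n,\rv)$.

\begin{theorem}[Neck decomposition \cite{JN}]\label{t:decomp}
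Assume $(A1)$ and $(A2)$, and let $0<\delta\le\delta(n,\rv)$. Then
\[B_1(p)\subset\bigcup_a\big(\cN_a\cap B_{r_a}(x_a)\big)\cup\bigcup_bB_{r_b}(x_b),\]
where $\cN_a\subset B_{2r_a}(x_a)$ is a $\delta$-neck region, $r_h(x_b)>2r_b$, all radii are at most one, and
\[\sum_ar_a^k+\sum_br_b^k\le C(n,\rv,\delta).\]
\end{theorem}

\section{Cylindrical maps and the conservation law}

\subsection{The excess}

\begin{definition}
A \emph{cylindrical map} is a map $F=(u,w)$ from an open subset of $M$ to $\dR^k\times\dR$ with $\Delta u_\alpha=0$ and $\Delta w=8$. Put $X_\alpha=\nabla u_\alpha$ and $N=\nabla w$. The \emph{defects} of $F$ are
\begin{gather*}
H_\alpha=\nabla^2u_\alpha,\qquad A=\nabla^2w-2g+2\,du_\alpha\otimes du_\alpha,\\
e_{\alpha\beta}=\langle X_\alpha,X_\beta\rangle-\delta_{\alpha\beta},\qquad\omega_\alpha=\langle X_\alpha,N\rangle,\qquad\gamma=|N|^2-4w.
\end{gather*}
For $s>0$ set
\[D_s(F)=s^2|H|^2+|A|^2+|e|^2+s^{-2}|\omega|^2+s^{-4}\gamma^2.\]
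We call $F$ \emph{admissible} on $B_s(x)$ if $|u|\le2s$ and $|w|\le2s^2$ there. The \emph{excess} of $B_s(x)$ is
\[\cE(x,s)=\min\Big\{1,\ \inf_{F\text{ admissible}}s^{-n}\int_{B_s(x)}D_s(F)\Big\}.\]
\end{definition}

The excess is scale invariant. The function $D_s(F)$ is unchanged when $u$ is composed with a rigid motion of $\dR^k$, and it vanishes for the model map $F_0=(y,|z|^2)$ on $X_\Gamma$.

Differentiating the definitions gives $\tr A=2\tr e$ and
\begin{equation}\label{e:grad}
\begin{gathered}
\nabla e_{\alpha\beta}=H_\alpha X_\beta+H_\beta X_\alpha,\qquad
\nabla\omega_\alpha=H_\alpha N+AX_\alpha-2e_{\alpha\beta}X_\beta,\\
\nabla\gamma=2AN-4\omega_\beta X_\beta.
\end{gathered}
\end{equation}
By \eqref{e:commute} we have $\cP(du_\alpha\otimes du_\alpha)=2H_\alpha\circ H_\alpha+2\mathring R(du_\alpha\otimes du_\alpha)$, and the last term is a contraction of $X$ with $\nabla H$. Therefore
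\begin{equation}\label{e:elliptic}
\cP H_\alpha=0,\qquad\cP A=H*H+X*\nabla H.
\end{equation}

\subsection{The conservation law}
In this subsection $\psi$, $\xi$ and the functions built from them are smooth functions of $(y,w)\in\dR^k\times\dR$. They are evaluated along $F$, and we assume that the compositions have compact support in the domain of $F$. We write $\partial_\alpha=\partial/\partial y_\alpha$.

\begin{proposition}[Conservation law]\label{p:conservation}
Let $F$ be a cylindrical map on an Einstein manifold, and let $\xi(y,w)$ take values in $\dR^k$. Put $\phi=\partial_\alpha\xi_\alpha$ and $\eta_\alpha=-4\partial_w(w\xi_\alpha)$. Then
\begin{equation}\label{e:conservation}
\begin{aligned}
\int\Big(\partial_\beta\eta_\alpha\langle H_\alpha,H_\beta\rangle-2\phi|H|^2
&+(\partial_w\eta_\alpha+\partial_\alpha\phi)\langle H_\alpha,A\rangle+\partial_w\phi\,|A|^2\Big)\\
&=\int\mathcal R_\xi(e,\omega,\gamma)+\lambda\int\mathcal R_\xi'.
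\end{aligned}
\end{equation}
Here $\mathcal R_\xi$ is a quadratic form whose coefficients are universal linear expressions in $\xi$ and its derivatives, polynomial in $w$. The term $\mathcal R'_\xi$ has the same support and satisfies $|\mathcal R_\xi'|\le C(\xi)(1+|\nabla F|^2)$.
\end{proposition}

\begin{proof}
Bochner's formula gives
\begin{gather*}
\tfrac12\Delta e_{\alpha\beta}=\langle H_\alpha,H_\beta\rangle+\lambda\langle X_\alpha,X_\beta\rangle,\qquad
\tfrac12\Delta\omega_\alpha=\langle H_\alpha,\nabla^2w\rangle+\lambda\omega_\alpha,\\
\tfrac12\Delta\gamma=|\nabla^2w|^2-16+\lambda|N|^2.
\end{gather*}
Since $\tr H_\alpha=0$ and $|g-du_\alpha\otimes du_\alpha|^2=4+|e|^2$, we have
\begin{gather*}
\langle H_\alpha,A\rangle=\langle H_\alpha,\nabla^2w\rangle+2H_\alpha(X_\beta,X_\beta),\\
|A|^2=|\nabla^2w|^2-16+4\nabla^2w(X_\beta,X_\beta)+4|e|^2.
\end{gather*}
Moreover,
\[H_\alpha(X_\beta,X_\beta)=X_\beta e_{\alpha\beta}-\tfrac12X_\alpha\tr e,\qquad
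\nabla^2w(X_\beta,X_\beta)=X_\beta\omega_\beta-\tfrac12N\tr e.\]
Hence
\begin{equation}\label{e:bochner}
\begin{aligned}
\langle H_\alpha,A\rangle&=\tfrac12\Delta\omega_\alpha+2X_\beta e_{\alpha\beta}-X_\alpha\tr e-\lambda\omega_\alpha,\\
|A|^2&=\tfrac12\Delta\gamma+4X_\beta\omega_\beta-2N\tr e+4|e|^2-\lambda|N|^2.
\end{aligned}
\end{equation}

Introduce the operators $\cD=8+4w\partial_w$ and $\cL=\Delta_y+\cD\partial_w$. The chain rule gives
\begin{equation}\label{e:chain}
\begin{aligned}
\dv(\psi X_\alpha)&=\partial_\alpha\psi+e_{\alpha\beta}\partial_\beta\psi+\omega_\alpha\partial_w\psi,\\
\dv(\psi N)&=\cD\psi+\omega_\beta\partial_\beta\psi+\gamma\,\partial_w\psi,\\
\Delta(\psi\circ F)&=\cL\psi+e_{\alpha\beta}\partial_\alpha\partial_\beta\psi+2\omega_\alpha\partial_\alpha\partial_w\psi+\gamma\,\partial_w^2\psi.
\end{aligned}
\end{equation}
Write $\doteq$ for equality modulo terms of the type on the right side of \eqref{e:conservation}. Integrating by parts and using \eqref{e:chain}, we obtain
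\begin{align*}
\int\psi\langle H_\alpha,H_\beta\rangle&\doteq\int\tfrac12e_{\alpha\beta}\cL\psi,\\
\int\psi\langle H_\alpha,A\rangle&\doteq\int\Big(\tfrac12\omega_\alpha\cL\psi-2e_{\alpha\beta}\partial_\beta\psi+\tr e\,\partial_\alpha\psi\Big),\\
\int\psi|A|^2&\doteq\int\Big(\tfrac12\gamma\cL\psi-4\omega_\beta\partial_\beta\psi+2\tr e\,\cD\psi\Big).
\end{align*}
We insert these formulas into the left side of \eqref{e:conservation}. We shall use
\begin{gather*}
\partial_\alpha\eta_\alpha=4\phi-\cD\phi,\qquad\partial_w\partial_\alpha\eta_\alpha=-\cD\partial_w\phi,\\
\partial_w\cL=\cL\partial_w+4\partial_w^2,\qquad[\cD,\cL]=-4\cD\partial_w.
\end{gather*}
The coefficient of $\tr e$ is
\[-\cL\phi+\partial_w\partial_\alpha\eta_\alpha+\Delta_y\phi+2\cD\partial_w\phi=0.\]
To collect the other terms, put
\[\Psi_\alpha=\tfrac12\cL\eta_\alpha-2\partial_w\eta_\alpha-2\partial_\alpha\phi,\qquad Z=\tfrac12\cL\phi-2\partial_w\phi.\]
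The coefficient of $e_{\alpha\beta}$ is $\partial_\beta\Psi_\alpha$. The coefficient of $\gamma$ is $\frac12\cL\partial_w\phi=\partial_wZ$. The coefficient of $\omega_\alpha$ is
\[\tfrac12\cL(\partial_w\eta_\alpha+\partial_\alpha\phi)-4\partial_\alpha\partial_w\phi=\partial_w\Psi_\alpha+\partial_\alpha Z.\]
By \eqref{e:chain}, the left side of \eqref{e:conservation} is therefore
\[\doteq\int\Big(\dv(\Psi_\alpha X_\alpha+ZN)-(\partial_\alpha\Psi_\alpha+\cD Z)\Big).\]
The divergence integrates to zero. Finally,
\[\partial_\alpha\Psi_\alpha+\cD Z=\tfrac12[\cD,\cL]\phi+2\cL\phi-2\Delta_y\phi=0.\qedhere\]
\end{proof}

\subsection{Cylindrical maps near the flat cone}

\begin{lemma}\label{l:model}
Consider a model sequence, points $x_i'\to x'\in L$ and a radius $t>0$.
\begin{enumerate}
\item[$(1)$] $\cE(x_i',t)\to0$.
\item[$(2)$] If $F_i$ is admissible on $B_t(x_i')$ and $\int D_t(F_i)\to0$, then after composing $u_i$ with a rigid motion, a subsequence converges locally uniformly to $F_0$.
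\end{enumerate}
\end{lemma}

\begin{proof}
For (1), approximate $(y-y(x'),|z|^2)$ on a larger ball by Lemma \ref{l:approx}. The resulting maps are admissible on $B_t(x_i')$ for large $i$. Their defects tend to zero away from $L$, and by (F3) they do not concentrate.

For (2), (F3) provides a limit $(u,w)$ whose defects vanish away from $L$. The components of $u$ are invariant affine functions with orthonormal gradients, so $u$ is a rigid motion of $y$. Then $A=0$ gives $w=|z|^2+b\cdot y+c$. The equation $\omega=0$ gives $b=0$, and $\gamma=0$ gives $c=0$.
\end{proof}

\begin{lemma}[Harmonic functions with small Hessian]\label{l:korn}
In the same setting, let $F_i\to F_0$ be cylindrical maps on $B_t(x_i')$, and let $f_i$ be locally uniformly bounded harmonic functions there. Suppose that $\kappa_i>0$ and
\[\|H(F_i)\|_{L^2}+\|\nabla^2f_i\|_{L^2}\le C\kappa_i.\]
Then
\[f_i=c_i+b_i\cdot u_i+\kappa_i\tilde f_i,\]
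where $c_i\in\dR$, the vectors $b_i\in\dR^k$ are bounded, and the $\tilde f_i$ are harmonic and locally uniformly bounded. If $f_i\to0$, then $b_i\to0$, and $\kappa_i^{-1}\nabla^2f_i$ does not concentrate.
\end{lemma}

\begin{proof}
Fix points $p_i$ converging to a point of $B_t(x')\setminus L$. Choose $c_i$ and $b_i$ so that $v_i=f_i-c_i-b_i\cdot u_i$ satisfies $v_i=0$ and $\nabla v_i\perp X_\alpha$ at $p_i$. Then $|b_i|\le C|\nabla f_i|(p_i)$, so $b_i$ has the stated properties and $\|\nabla^2v_i\|_{L^2}\le C\kappa_i$.

Let $t'<t$ be close to $t$, and let $m_i$ be the mean of $|\nabla v_i|$ on $B_{t'}(x_i')$. The Poincar\'e inequality gives $\big\||\nabla v_i|-m_i\big\|_{L^2(B_{t'})}\le C\kappa_i$. By the mean value inequality, $|\nabla v_i|\le C(m_i+\kappa_i)$ on compact subsets of this ball.

Suppose that $m_i/\kappa_i\to\infty$ along a subsequence. Then $v_i/m_i$ subconverges to an invariant affine function whose gradient has length one and is orthogonal to $L$. No such function exists. Thus $m_i\le C\kappa_i$, and $\tilde f_i=v_i/\kappa_i$ is locally uniformly bounded. The last claim follows from (F3) and the identity $\kappa_i^{-1}\nabla^2f_i=\kappa_i^{-1}b_i\cdot H+\nabla^2\tilde f_i$.
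\end{proof}

In a neck region, we call $(x,s)$ an \emph{interior pair} if $x\in\cC$, $r_x\le s\le1$ and $B_{2s}(x)\subset B_2(p)$. A point $\bar x$ is \emph{exterior} to this pair if $d(\bar x,x)\le s/4$ and $d(\bar x,\cC)\ge s/16$.

\begin{lemma}[The excess controls the curvature]\label{l:curv}
Assume $(A1)$ and $(A2)$, and let $\delta\le\delta(n,\rv)$. If $\bar x$ is exterior to an interior pair $(x,s)$, then $s/100\le\rho(\bar x)\le s$ and
\[s^{j+2}|\nabla^j\Rm|(\bar x)\le C(n,\rv,j)\,\cE(x,s)^{1/2}.\]
\end{lemma}

\begin{proof}
Rescale so that $s=1$. Any sequence of such configurations with $\delta\to0$ subconverges to a model sequence. By $(n3)$, the limit of $\bar x$ has distance at least $1/32$ from $L$. So for small $\delta$ the ball $B_{1/100}(\bar x)$ is smoothly close to a flat ball, which gives the lower bound for $\rho(\bar x)$. The upper bound holds because the vertex $o$ is singular.

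By Lemma \ref{l:model} there is $\eps_0>0$ such that the following hold for small $\delta$. First, $\cE(x,1)<\eps_0^2$. Second, for every admissible $F$ with $\eps^2:=\int_{B_1(x)}D_1(F)\le\eps_0^2$, the $n-3$ vectors $X_\alpha,N$ are uniformly bounded and uniformly linearly independent on $B_{1/200}(\bar x)$.

Interior estimates for \eqref{e:elliptic}, applied first to $H$ and then to $A$, give $|H|+|\nabla H|+|\nabla A|\le C\eps$ on $B_{1/200}(\bar x)$. By \eqref{e:commute},
\[\Rm(\cdot,\cdot)X_\alpha=\pm d^\nabla H_\alpha,\qquad\Rm(\cdot,\cdot)N=\pm d^\nabla A+H*X.\]
Lemma \ref{l:algebra} now gives $|\Rm|\le C\eps$ on this ball. Apply \eqref{e:shi} and take the infimum over $F$.
\end{proof}

\section{Defect measures}

A \emph{blow-up sequence} consists of a model sequence, numbers $\eps_i\to0^+$, and cylindrical maps $F_i$ on $B_1(x_i)$ converging locally uniformly to $F_0$, such that
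\begin{equation}\label{e:blowup}
\int_{B_1(x_i)}D_1(F_i)\le\eps_i^2,\qquad\lambda_i/\eps_i^2\to0.
\end{equation}
We fix one for the whole section and drop the index $i$ from the defects.

\subsection{Structure of the limit}

\begin{lemma}\label{l:limit}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item[$(1)$] Away from $L$, $\eps_i^{-1}(H,A,e,\omega,\gamma)$ converges smoothly to a limit $(\hat H,\hat A,\hat e,\hat\omega,\hat\gamma)$. The limit extends smoothly to the Euclidean unit ball, and its $C^1$ norm on $B_{1/2}$ is at most $C(n,|\Gamma|)$.
\item[$(2)$] $\eps_i^{-1}(e,\omega,\gamma)$ does not concentrate.
\item[$(3)$] There are Radon measures $Q_{\alpha\beta}$, $P_\alpha$, $V$ on $L\cap B_1$ such that
\begin{gather*}
\eps_i^{-2}\langle H_\alpha,H_\beta\rangle\rightharpoonup\langle\hat H_\alpha,\hat H_\beta\rangle+Q_{\alpha\beta},\qquad
\eps_i^{-2}\langle H_\alpha,A\rangle\rightharpoonup\langle\hat H_\alpha,\hat A\rangle+P_\alpha,\\
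\eps_i^{-2}|A|^2\rightharpoonup|\hat A|^2+V,
\end{gather*}
where functions are identified with their multiples of the volume measure. The matrix valued measure $\left(\begin{smallmatrix}Q&P\\P^t&V\end{smallmatrix}\right)$ is positive semidefinite.
\end{enumerate}
\end{lemma}

\begin{proof}
Smooth convergence follows from \eqref{e:blowup}, interior estimates for \eqref{e:elliptic}, and \eqref{e:grad}. The limits lie in $L^2$. Away from $L$ they satisfy
\[\Delta\hat H=0,\qquad\Delta\hat A=X*\nabla\hat H,\]
as well as \eqref{e:grad}, with $X_\alpha=\partial_\alpha$ and $N=2z$. Apply Lemma \ref{l:remove} to $\hat H,\hat A,\hat e,\hat\omega,\hat\gamma$, in this order. The same equations give the $C^1$ bound. This proves (1).

By \eqref{e:grad} and (F3), $\eps_i^{-1}(e,\omega,\gamma)$ is bounded in $W^{1,2}_{loc}$, and hence in $L^{2n/(n-2)}_{loc}$. This proves (2).

The Gram matrices of $\eps_i^{-1}(H_\alpha,A)$ have bounded mass, so they subconverge to a positive semidefinite matrix valued measure. Away from $L$ it is given by (1). Its restriction to $L$ is the measure in (3).
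\end{proof}

We call $\nu=\tr Q+V$ the \emph{defect measure}. The next statement is what rules out sparse bubbles.

\begin{proposition}\label{p:ac}
On $L\cap B_1\subset\dR^k$, the distributions
\begin{equation}\label{e:system}
\nabla V+8P\qquad\text{and}\qquad4\dv\big(Q+\tfrac12(\tr Q)I\big)+\nabla\dv P
\end{equation}
are smooth. Consequently, if $\nu(\Omega)>0$ for an open set $\Omega\subset L\cap B_1$, then the absolutely continuous part of $\nu$ is nonzero on $\Omega$.
\end{proposition}

\begin{proof}
There is nothing to prove if $k=0$. Let $\zeta(y)$ be a vector field supported in a compact subset $K$ of $L\cap B_1$. Let $\chi(w)$ be a cutoff function equal to one near $w=0$, with support so small that $\{y\in K,\ |z|^2\in\operatorname{supp}\chi\}$ is compactly contained in $B_1$. For large $i$ we may apply Proposition \ref{p:conservation} to $F_i$, on a ball slightly smaller than $B_1(x_i)$, with $\xi=w\chi\zeta$ or $\xi=\chi\zeta$. Divide by $\eps_i^2$ and let $i\to\infty$.

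The term containing $\lambda_i$ disappears by \eqref{e:blowup}. By Lemma \ref{l:limit}, every other term which does not involve $Q$, $P$ or $V$ is an integral over $X_\Gamma$ of a $y$-derivative of $\zeta$ against a smooth function. After integrating in $z$, and by parts in $y$, these terms add up to $\int\zeta\cdot G\,dy$. Here $G$ is smooth and does not depend on $\zeta$.

The remaining terms are evaluated at $w=0$. For $\xi=w\chi\zeta$ we have $\eta=-8w\zeta$ and $\phi=w\dv\zeta$ near $w=0$, so these terms are
\[-8\int\zeta_\alpha\,dP_\alpha+\int\dv\zeta\,dV.\]
For $\xi=\chi\zeta$ we have $\eta=-4\zeta$ and $\phi=\dv\zeta$ near $w=0$, so they are
\[-4\int\partial_\beta\zeta_\alpha\,dQ_{\alpha\beta}-2\int\dv\zeta\,d(\tr Q)+\int\partial_\alpha\dv\zeta\,dP_\alpha.\]
This proves that both distributions in \eqref{e:system} are smooth.

In particular $\nabla V$ is a measure. So $V$ is given by a $BV_{loc}$ function and is absolutely continuous. If $V(\Omega)>0$, we are done. Otherwise $P=0$ on $\Omega$ by semidefiniteness, and $S=Q+\frac12(\tr Q)I$ has smooth divergence there. Since $Q\ge0$, the measures $|S|$ and $\tr Q$ are comparable, and $dS/d|S|$ is positive definite almost everywhere. By Theorem \ref{t:DPR}, $S$ has no singular part on $\Omega$. Thus $\nu=\tr Q$ is absolutely continuous on $\Omega$.
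\end{proof}

\subsection{Decay and growth of the excess}

\begin{lemma}[Decay]\label{l:decay}
There is $C_0=C_0(n,|\Gamma|)$ such that if $\sigma\le1/4$ and $\nu(B_{2\sigma})=0$, then
\[\limsup_i\eps_i^{-2}\cE(x_i,\sigma)\le C_0\sigma^2.\]
\end{lemma}

\begin{proof}
Put $T=-\frac12\hat e(o)$, $b=-\hat\omega(o)$ and $c=\frac14\hat\gamma(o)$. Let $f$ be the quadratic form on $\dR^n$ with Hessian $-\hat A(o)-4T_{\alpha\beta}\,dy_\alpha\otimes dy_\beta$. It is $\Gamma$-invariant, and it is harmonic because $\tr\hat A=2\tr\hat e$. Choose harmonic functions $f_i\to f$ by Lemma \ref{l:approx}. Define cylindrical maps $F_i'$ by
\[u_i'=(I+\eps_iT)u_i,\qquad w_i'=w_i+\eps_i(f_i+b\cdot u_i+c).\]
They converge to $F_0$, so they are admissible on $B_\sigma(x_i)$ for large $i$.

By (F3), the difference between the defects of $F_i'$ and of $F_i$, divided by $\eps_i$, does not concentrate. The normalized defects of $F_i'$ converge away from $L$ to
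\begin{gather*}
\hat H'=\hat H,\qquad\hat e'=\hat e+2T,\qquad\hat A'=\hat A+\nabla^2f+4T_{\alpha\beta}\,dy_\alpha\otimes dy_\beta,\\
\hat\omega'_\alpha=\hat\omega_\alpha+\partial_\alpha f+b_\alpha,\qquad
\hat\gamma'=\hat\gamma+2Nf-4(f+b\cdot y+c).
\end{gather*}
The last four vanish at $o$. So on $B_\sigma$ we have $|\hat H'|\le C$ and $|\hat e'|+|\hat A'|\le C\sigma$. Since $|N|\le2\sigma$ there, the identities \eqref{e:grad} give first $|\hat\omega'|\le C\sigma^2$ and then $|\hat\gamma'|\le C\sigma^3$. As $\nu(B_{2\sigma})=0$, nothing concentrates on $\overline B_\sigma$. Hence
\[\limsup_i\eps_i^{-2}\sigma^{-n}\int_{B_\sigma(x_i)}D_\sigma(F_i')\le C\sigma^2.\qedhere\]
\end{proof}

The excess is an infimum. To bound it from below, we must check that a different choice of cylindrical map cannot remove the defect measure.

\begin{lemma}[Growth]\label{l:growth}
If $x_i'\to x'\in L$ and $\overline B_t(x')\subset B_1$, then
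\[\liminf_i\eps_i^{-2}\cE(x_i',t)\ge t^{-k-2}\,\nu(B_t(x')).\]
\end{lemma}

\begin{proof}
We may assume that the lower limit is a finite limit. Choose admissible maps $F_i'$ on $B_t(x_i')$ which realize the excess up to $o(\eps_i^2)$. By Lemma \ref{l:model} we may arrange, without changing $D_t(F_i')$, that $F_i'\to F_0$. We claim that
\begin{equation}\label{e:same}
\eps_i^{-1}(H'-H)\quad\text{and}\quad\eps_i^{-1}(A'-A)\quad\text{do not concentrate in }B_t(x').
\end{equation}

The components of $u_i'-u_i$ are harmonic, tend to zero, and have Hessian $O(\eps_i)$ in $L^2$. Lemma \ref{l:korn} gives the first half of \eqref{e:same}. It also gives matrices $T_i\to I$ such that $du_i'=T_i\,du_i+O(\eps_i)$ locally uniformly. Thus
\[I+e'=T_i(I+e)T_i^t+O(\eps_i).\]
Both $e$ and $e'$ are $O(\eps_i)$ in $L^2$. Hence $T_iT_i^t=I+O(\eps_i)$, and then also $T_i^tT_i=I+O(\eps_i)$. It follows that $du'_\alpha\otimes du'_\alpha-du_\alpha\otimes du_\alpha=O(\eps_i)$, that is,
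\[A'-A=\nabla^2(w_i'-w_i)+O(\eps_i)\]
locally uniformly. So the harmonic functions $w_i'-w_i\to0$ have Hessian $O(\eps_i)$ in $L^2_{loc}$. Lemma \ref{l:korn}, applied on smaller balls, gives the second half of \eqref{e:same}.

Now fix $t'<t$. Integrate $t^2|H'|^2+|A'|^2$ over the part of $B_{t'}(x_i')$ near the axis, let $i\to\infty$, and then shrink the neighborhood of the axis. By \eqref{e:same},
\[\liminf_i\eps_i^{-2}\int_{B_t(x_i')}D_t(F_i')\ge(t^2\tr Q+V)(B_{t'}(x'))\ge t^2\nu(B_{t'}(x')).\]
Multiply by $t^{-n}$ and let $t'\to t$.
\end{proof}

\section{Dini estimate on neck regions}

In this section $(M,g,p)$ satisfies (A1) and (A2), and $\cN\subset B_2(p)$ is a $\delta$-neck region. The excess at one scale turns out to be dominated by its values at larger and at smaller scales.

\begin{proposition}[Superconvexity]\label{p:super}
Let $q,\theta\in(0,1]$. There are a dyadic number $\sigma\le1/32$, an integer $J$ and $\delta_0>0$, depending only on $n,\rv,q,\theta$, with the following property. Let $\delta\le\delta_0$, let $(x,s)$ be an interior pair with $r_x\le\delta_0s$, and put $t=\sigma s$. Then
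\begin{equation}\label{e:super}
\cE(x,t)^q\le\theta\,\cE(x,s)^q+\theta\sum_{l=1}^J2^{-ql}\,t^{-k}\int_{B_{3t}(x)}\cE(x',2^{-l}t)^q\,d\mu(x')+Js^{2q}.
\end{equation}
\end{proposition}

\begin{proof}
By noncollapsing, the groups which occur below have order at most $C(n,\rv)$. So we may choose $\sigma$ with $C_0\sigma^2<\theta^{1/q}$ for all of them, where $C_0$ is the constant of Lemma \ref{l:decay}.

Suppose that the conclusion fails with $J=i$ and $\delta_0=1/i$ for every $i$, at pairs $(x_i,s_i)$. Rescale so that $s_i$ becomes one. By $(n2)$ we obtain a model sequence, whose Einstein constants satisfy $|\lambda_i|\le(n-1)s_i^2$. Put
\[\eps_i^2=\theta^{-1/q}\,\cE(x_i,\sigma).\]
The failure of \eqref{e:super} shows that $\eps_i>0$, that $s_i^2/\eps_i^2\to0$, and that $\cE(x_i,1)<\eps_i^2$. It also shows that, for each fixed $l$ and all large $i$,
\begin{equation}\label{e:fail}
\eps_i^{-2q}\int_{B_{3\sigma}(x_i)}\cE(x',2^{-l}\sigma)^q\,d\mu_i(x')\le2^{ql}\sigma^k,
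\end{equation}
where $\mu_i$ is the rescaled packing measure. By Lemma \ref{l:model}, $\eps_i\to0$, and we may choose maps $F_i$ which form a blow-up sequence. Let $\nu$ be its defect measure.

If $\nu(B_{2\sigma})=0$, then Lemma \ref{l:decay} gives $\theta^{1/q}\le C_0\sigma^2$, contrary to the choice of $\sigma$. So by Proposition \ref{p:ac}, the density $\vartheta$ of the absolutely continuous part of $\nu$ satisfies
\begin{equation}\label{e:positive}
\int_{L\cap B_{2\sigma}}\vartheta^q\,dy>0.
\end{equation}

We next identify the limit $\cC_\infty$ of the center sets. By $(n4)$, the radii of the centers in $B_1(x_i)$ tend to zero uniformly. By $(n3)$, $\cC_\infty\cap B_1\subset L$. Conversely, suppose that $a\in L\cap B_{1/10}$ has distance $d>0$ from $\cC_\infty$, attained at $x'$. Then $d\le1/10$, because $o\in\cC_\infty$. Apply $(n3)$ at scale $2d$ to centers $x_i'\to x'$. The maps $\iota_{x_i',2d}$ subconverge to an isometry, which respects the singular set. So $L_{x_i',2d}$ converges to $L\cap\overline B_{2d}(x')$, and we get $d\le2\tau d$. This is absurd, so $L\cap B_{1/10}\subset\cC_\infty$.

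By Theorem \ref{t:structure}, the $\mu_i$ therefore subconverge on $B_{3\sigma}$ to a measure $\mu_\infty$ on $L$ with $\mu_\infty\ge c\,dy$, where $c=c(n,\rv)>0$.

Fix $l$ and write $t_l=2^{-l}\sigma$. The function $y\mapsto\nu(B_{t_l}(y))$ is lower semicontinuous, and Lemma \ref{l:growth} holds along every convergent sequence of centers. Fatou's lemma for weakly convergent measures, together with \eqref{e:fail}, gives
\[c\,t_l^{-2q}\int_{L\cap B_{2\sigma}}\big(t_l^{-k}\nu(B_{t_l}(y))\big)^q\,dy\le2^{ql}\sigma^k.\]
Since $t_l^{-2q}=4^{ql}\sigma^{-2q}$, the integral tends to zero as $l\to\infty$. But its integrand converges almost everywhere to a positive constant times $\vartheta^q$. By Fatou's lemma this contradicts \eqref{e:positive}.
\end{proof}

From now on, sums over scales run over the numbers $2^{-m}$ with $m\ge0$.

\begin{theorem}[Dini estimate]\label{t:dini}
For $q\in(0,1]$ and $\delta\le\delta(n,\rv,q)$,
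\[\int_{B_{5/4}(p)}\ \sum_{r_x\le s\le1}\cE(x,s)^q\ d\mu(x)\le C(n,\rv,q).\]
\end{theorem}

\begin{proof}
Choose $\theta$ so that
\[\theta\Big(1+\frac{3^k\Lambda}{2^q-1}\Big)\le\frac12,\]
and let $\sigma,J,\delta_0$ be given by Proposition \ref{p:super}. We may decrease $\delta_0$ so that $2\delta_0\le2^{-J}\sigma$. Let $\delta\le\delta_0$. Define $E(x,s)=\cE(x,s)^q$ if $s\ge r_x$, and $E(x,s)=0$ otherwise. Note that $E\le1$.

For $x\in\cC\cap B_{3/2}(p)$ and $t\le\sigma/8$ we claim that
\begin{equation}\label{e:pointwise}
\begin{aligned}
E(x,t)\le\theta E(x,t/\sigma)&+\theta\sum_{l=1}^J2^{-ql}t^{-k}\int_{B_{3t}(x)}E(x',2^{-l}t)\,d\mu(x')\\
&+Ct^{2q}+\mathbf 1_{\{r_x\le t\le r_x/\delta_0\}}.
\end{aligned}
\end{equation}
This is clear when $t\le r_x/\delta_0$. Otherwise Proposition \ref{p:super} applies with $s=t/\sigma$. By $(n4)$, every center $x'\in B_{3t}(x)$ then has $r_{x'}\le2\delta_0s\le2^{-J}t$. So $E=\cE^q$ in all the terms of \eqref{e:super}, and the claim follows.

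Let $\varphi$ be a $4$-Lipschitz function with values in $[0,1]$ which equals one on $B_{5/4}(p)$ and vanishes outside $B_{3/2}(p)$. Put
\[S(t)=\int\varphi(x)E(x,t)\,d\mu(x).\]
If $x'\in\cC\cap B_{7/4}(p)$ and $E(x',2^{-l}t)\ne0$, then $r_{x'}\le t$, and Theorem \ref{t:structure} gives
\[t^{-k}\int_{B_{3t}(x')}\varphi\,d\mu\le3^k\Lambda\big(\varphi(x')+12t\big).\]
Multiply \eqref{e:pointwise} by $\varphi$, integrate, and use Fubini's theorem. For $t\le\sigma/8$ we obtain
\[
\begin{aligned}
S(t)\le\theta S(t/\sigma)&+3^k\Lambda\theta\sum_{l=1}^J2^{-ql}S(2^{-l}t)+C(t+t^{2q})\\
&+\mu\big(\{x\in B_{3/2}(p):\ r_x\le t\le r_x/\delta_0\}\big).
\end{aligned}
\]
The sum $\Sigma=\sum_{t\le1}S(t)$ is finite, because $\inf r_x>0$. Each center contributes to the last term at no more than $1+\log_2(1/\delta_0)$ scales. The scales $t>\sigma/8$ contribute at most $C$ to $\Sigma$. Summing over $t$ therefore gives $\Sigma\le\frac12\Sigma+C$.
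\end{proof}

\section{Proof of the curvature estimates}

We first pass from sums over the centers to integrals over the neck region.

\begin{lemma}\label{l:integrate}
Assume $(A1)$ and $(A2)$, and let $\cN\subset B_2(p)$ be a $\delta$-neck region with $\delta\le\delta(n,\rv)$. Let $G$ and $\Theta$ be nonnegative functions such that $G(\bar x)\le s^{-4}\Theta(x,s)$ whenever $\bar x$ is exterior to an interior pair $(x,s)$. Then
\[\int_{\cN\cap B_1(p)\cap\{d(\cdot,\cC)\le1/200\}}G\le C(n,\rv)\int_{B_{5/4}(p)}\ \sum_{r_x\le s\le1/8}\Theta(x,s)\,d\mu(x).\]
\end{lemma}

\begin{proof}
Let $\bar x$ lie in the domain of integration, let $d=d(\bar x,\cC)$, and let $x_0$ be a nearest center. Then $d>r_{x_0}$. Let $s$ be the dyadic number in $[8d,16d)$.

Every center $x\in B_d(x_0)$ lies in $B_{5/4}(p)$ and has $r_x\le2d\le s$. So $(x,s)$ is an interior pair, and $\bar x$ is exterior to it. Since $\mu(B_d(x_0))\ge\Lambda^{-1}d^k$, averaging over such $x$ gives
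\[G(\bar x)\le Cs^{-n}\int_{B_s(\bar x)\cap B_{5/4}(p)\cap\{r_x\le s\}}\Theta(x,s)\,d\mu(x).\]
Integrate over the points $\bar x$ which belong to a given $s$, using $\Vol(B_s(x))\le Cs^n$. Then sum over $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:allq}]
Put $G=(\rho^{j+2}|\nabla^j\Rm|)^q\rho^{-4}$ and $q'=\min\{q/2,1\}$. By \eqref{e:shi}, $G\le C\rho^{-4}$ everywhere.

Consider first a $\delta$-neck region in $B_2(p)$, with $\delta$ small enough for Lemma \ref{l:curv} and for Theorem \ref{t:dini} with exponent $q'$. By Lemma \ref{l:curv}, the hypothesis of Lemma \ref{l:integrate} holds with $\Theta=C\cE^{q'}$. At the remaining points of $\cN\cap B_1(p)$ we have $\rho\ge c(n,\rv)$ by Theorem \ref{t:structure}(2). Hence
\begin{equation}\label{e:neckbound}
\int_{\cN\cap B_1(p)}G\le C(n,\rv,j,q).
\end{equation}

Now apply Theorem \ref{t:decomp}, and discard the pieces which miss $B_1(p)$. By volume comparison, the remaining balls, rescaled to unit size, satisfy (A1) and (A2) with a constant $\rv'(n,\rv)$. We choose $\delta$ in terms of $n,\rv',q$. Rescaling \eqref{e:neckbound} gives
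\[\int_{\cN_a\cap B_{r_a}(x_a)}G\le Cr_a^{n-4}.\]
On $B_{r_b}(x_b)$ we have $\rho\ge c(n)r_b$, so $\int_{B_{r_b}(x_b)}G\le Cr_b^{n-4}$. By the content bound,
\[\int_{B_1(p)}G\le C\Big(\sum_ar_a^{n-4}+\sum_br_b^{n-4}\Big)\le C(n,\rv,j,q).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
The statement is trivial if $M$ is flat. Otherwise take $q=4/(j+2)$ in Theorem \ref{t:allq}. The powers of $\rho$ then cancel.
\end{proof}

\appendix
\section{Critical estimates for harmonic functions}

Here we prove Theorem \ref{t:main}(b). Let $\cN\subset B_2(p)$ be a $\delta$-neck region in a manifold satisfying (A1) and (A2). Let $f$ be harmonic on $B_2(p)$ with $|\nabla f|\le1$, and put
\[h(x,s)=s^{2-n}\int_{B_s(x)}|\nabla^2f|^2.\]
By Bochner's formula and a Cheeger--Colding cutoff function, $h\le C(n)$ at every interior pair.

\begin{lemma}\label{l:harm}
There are a dyadic number $\sigma_1(n)\le1/4$ and a constant $K(n,\rv)$ such that, for $\delta\le\delta(n,\rv)$ and every interior pair $(x,s)$,
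\[h(x,\sigma_1s)\le\tfrac14h(x,s)+K\,\cE(x,s).\]
\end{lemma}

\begin{proof}
Suppose not. After rescaling we have a model sequence and harmonic functions $f_i$ with $|\nabla f_i|\le1$ and $f_i(x_i)=0$, such that
\[\kappa_i^2:=h(x_i,\sigma_1)>\tfrac14h(x_i,1)+i\,\cE(x_i,1).\]
The $\kappa_i$ are bounded. By Lemma \ref{l:model} there are cylindrical maps $F_i\to F_0$ on $B_1(x_i)$ with $\int D_1(F_i)=o(\kappa_i^2)$. Lemma \ref{l:korn} gives locally uniformly bounded harmonic functions $\tilde f_i$ with
\[\kappa_i^{-1}\nabla^2f_i-\nabla^2\tilde f_i\to0\quad\text{in }L^2.\]
By (F3) and Lemma \ref{l:remove}, $\tilde f_i$ subconverges to a function $\tilde f$ which is harmonic on the Euclidean unit ball, and $\nabla^2\tilde f_i$ does not concentrate. Hence
\[\int_{B_1}|\nabla^2\tilde f|^2\le4,\qquad\sigma_1^{2-n}\int_{B_{\sigma_1}}|\nabla^2\tilde f|^2=1.\]
The Euclidean mean value inequality gives $1\le C(n)\sigma_1^2$. This is false for small $\sigma_1(n)$.
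\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(b)]
We begin on a neck region, with $f$ as above. Put $q'=\min\{2/j,1\}$, and take $\delta$ small enough for Lemma \ref{l:harm} and for Theorem \ref{t:dini} with exponent $q'$. Raise the inequality of Lemma \ref{l:harm} to the power $q'$ and sum over the scales. For $x\in\cC\cap B_{5/4}(p)$ this gives
\[\sum_{r_x\le s\le1/8}h(x,s)^{q'}\le C+C\sum_{r_x\le s\le1/8}\cE(x,s)^{q'}.\]
By Theorem \ref{t:dini}, the $\mu$-integral of the left side over $B_{5/4}(p)$ is at most $C(n,\rv,j)$.

If $\bar x$ is exterior to an interior pair $(x,s)$, then the geometry near $\bar x$ is bounded at scale $s$. Interior estimates for $\cP\nabla^2f=0$ give $s^j|\nabla^{j+1}f|(\bar x)\le Ch(x,s)^{1/2}$. So Lemma \ref{l:integrate} applies with $G=|\nabla^{j+1}f|^{4/j}$ and $\Theta=Ch^{q'}$. At the remaining points of $\cN\cap B_1(p)$, $G$ is bounded by Theorem \ref{t:structure}(2) and interior estimates. Thus
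\[\int_{\cN\cap B_1(p)}|\nabla^{j+1}f|^{4/j}\le C(n,\rv,j).\]

Now let $f$ be as in the theorem. Cover $B_1(p)$ by $C(n)$ balls of radius $1/100$ with centers in $B_1(p)$, and apply Theorem \ref{t:decomp} to each of them. All the pieces which meet these balls, together with their doubles, lie in $B_{3/2}(p)$. There $|\nabla f|\le C(n)$ by \cite{CY}. By the last display and scaling, each neck region contributes at most $Cr_a^{n-4}$ to the integral. On $B_{r_b}(x_b)$ we have $|\nabla^{j+1}f|\le Cr_b^{-j}$, so this ball contributes at most $Cr_b^{n-4}$. The content bound finishes the proof.
\end{proof}

\end{document}
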